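\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\prf}{\noindent{\bf Proof:\ }}
\newcommand{\prfe}{\hspace*{\fill}$\bullet$\par\smallskip}
\newcommand{\assertion}[2]{\par\smallskip\noindent{\bf Assertion #1:} {\em #2}\par\smallskip}

\title{Static stellar dynamic models\\ without axial or mirror symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth, compactly supported, static solutions of the gravitational Vlasov-Poisson system whose spatial density has neither an axis of rotational symmetry nor a plane of reflection symmetry. The only nontrivial Euclidean motion which preserves them is $x\mapsto -x$. Triaxial solutions are obtained as well. Continuous families of such solutions issue from every spherically symmetric steady state in a large class, which includes all those from which Rein obtained axially symmetric families. This answers a question of Tremaine on the existence of equilibria with less than triaxial symmetry. The solutions consist of nested spheroidal shells with different axes, placed in the homogeneous core of a spherical system.
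\end{abstract}

\section{Introduction}

A galaxy in which close encounters between stars play no role is modelled by a distribution function $f\ge 0$ of position $x\in\R^3$ and velocity $v\in\R^3$, transported by its own gravitational field. In suitable units its equilibria are the solutions of the time-independent Vlasov-Poisson system
\begin{equation}\label{vlasov}
v\cdot\nabla_x f-\nabla U\cdot\nabla_v f=0,
\end{equation}
\begin{equation}\label{poisson}
\Delta U=4\pi\rho,\qquad \rho(x)=\int f(x,v)\,dv ,
\end{equation}
where $\rho$ is the spatial density and $U$ the potential. If $f$ is not differentiable, (\ref{vlasov}) means that $f$ is constant along the orbits of $\ddot x=-\nabla U(x)$. A steady state is called static if $\int v f\,dv=0$ everywhere.

This paper is concerned with how much symmetry a static solution of finite mass and finite radius must have. The usual way to satisfy (\ref{vlasov}) is to let $f$ depend on conserved quantities. The particle energy
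\[
E=\tfrac12|v|^2+U(x)
\]
is always available, but a steady state which depends on $E$ alone is spherically symmetric \cite{GNN,AES}. Further conserved quantities normally come from a continuous symmetry of $U$. With spherical symmetry one has
\[
L=|x\times v|^2 ,
\]
which leads to the solutions of \cite{BFH}. With axial symmetry one component of $x\times v$ is conserved. {\sc Rein} \cite{R} used this to embed isotropic spherical steady states in families of axially symmetric ones, and so proved that static solutions need not be spherical. Axially symmetric steady states were later obtained by minimization \cite{GR}, with a dependence on Jacobi's integral \cite{Sch}, with prescribed mass and by global continuation \cite{SW1,SW2}, and in general relativity \cite{AKR}. Axial symmetry is built into all these constructions. The non-axisymmetric solutions in \cite{CPD,JS} are time-independent only in a rotating frame.

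In astrophysics there is a large literature on triaxial equilibria, for instance \cite{Schw,St,HZ,SE}. These models rest on numerical computation or on singular distribution functions, and we know of no proof that a triaxial static solution with compact support exists. They also retain three planes of reflection symmetry. {\sc An, Evans}, and {\sc Sanders} \cite[Sect.~6]{AES} state as an open problem a question which they attribute to {\sc Tremaine}: are there isolated static equilibria with less symmetry than that? They expect the answer to be negative.

We show that it is affirmative. Every spherically symmetric steady state admitted in \cite{R}, and every one with a $C^1$ ansatz function of $E$ and $L$ and a cut-off energy below the escape energy, is the end point of a continuous family of smooth, compactly supported, static solutions whose symmetry group is $\{\pm id\}$. Triaxial and axially symmetric families arise in the same way. We are not able to remove the remaining symmetry $x\mapsto-x$, and our solutions are spherically symmetric outside a small ball.

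The idea is as follows. We first alter the given state so that $\rho$ is constant near the origin. There the potential is that of an isotropic harmonic oscillator, and this potential separates in spheroidal coordinates with respect to {\em every} axis. It can therefore be perturbed inside a spheroidal shell without destroying integrability. We perturb it in several nested shells with different axes. The resulting potential has no continuous symmetry, and we know of no global conserved quantity besides $E$. However, an orbit which meets only one shell and stays in the core has three conserved quantities. We arrange that $f$ depends only on $E$ along all orbits for which no further conserved quantity is available. With the potential thus prescribed, the Poisson equation is a linear integral equation for $f$. It can be solved exactly with orbits which keep away from the neighbouring shells.

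Separable (St\"ackel) potentials and their integrals are classical, cf.\ \cite{LB,dZ}. Prescribing the potential and solving for $f$ goes back to {\sc Eddington} and underlies the method of {\sc Schwarzschild} \cite{Schw}. Abel inversion in terms of turning points was used for oblate St\"ackel models in \cite{B,RZ}. What we add is the gluing of differently oriented, compactly supported St\"ackel perturbations, and the exact solution of the linear problem with control on support, smoothness, and sign. Section~2 contains the theorem and reduces it to two propositions. The homogeneous core is constructed in Section~3 and the shells in Section~4.

For the initial value problem and for stability, which are not treated here, we refer to \cite{Pf,LP,LMR} and the survey \cite{R2}. A similar symmetry question for magnetohydrostatic equilibria, Grad's conjecture, was recently settled in \cite{GLT} by different methods.

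\section{The main result}

We write $B_R$ for the closed ball of radius $R$ about the origin, and $\|\cdot\|_{k,\infty}$ for the supremum norm of a function and its derivatives up to order $k$. Fix $N\ge1$ and unit vectors $n_1,\dots,n_N\in\R^3$, and let
\[
S:=\{A\in O(3)\mid An_j=\pm n_j,\ j=1,\dots,N\}.
\]
The spherically symmetric steady state $(f_0,\rho_0,U_0)$ from which we start is subject to the following assumptions.
\begin{itemize}
\item[($\Phi1$)] $\Phi:\R\times[0,\infty[\to[0,\infty[$ vanishes for $E\ge E_0$, and either

(A) $\Phi(E,L)=\phi(E)$ with $\phi\in L^p_{loc}(\R)$ for some $2<p<\infty$, or

(B) $\Phi\in C^1(\R\times[0,\infty[)$.
\item[($\Phi2$)] $f_0=\Phi(E,L)$ is a nontrivial steady state with spherically symmetric potential $U_0\in C^2(\R^3)$, and $\lim_{|x|\to\infty}U_0(x)>E_0$.
\end{itemize}

\noindent{\bf Remark:} The hypotheses $(\phi1)$, $(\phi2)$ of \cite{R} imply ($\Phi1$)(A) and ($\Phi2$). In particular, all polytropes $\phi(E)=(E_0-E)_+^\mu$ with $-\frac12<\mu<\frac72$ are admitted. Case (B) adds anisotropic states, including those with a vacuum region at the centre.

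\medskip

\noindent{\bf Theorem:}
{\em Assume {\rm($\Phi1$)} and {\rm($\Phi2$)}. There exist $\gamma_0>0$ and solutions $(f^\gamma,\rho^\gamma,U^\gamma)$ of {\rm(\ref{vlasov}), (\ref{poisson})}, $0\le\gamma<\gamma_0$, with $(f^0,\rho^0,U^0)=(f_0,\rho_0,U_0)$ and the following properties.
\begin{itemize}
\item[\rm(i)] For $\gamma>0$ we have $0\le f^\gamma\in C_c^\infty(\R^6)$ and $U^\gamma\in C^\infty(\R^3)\cap C_b^2(\R^3)$. The function $f^\gamma$ is even in $v$, so the solution is static.
\item[\rm(ii)] For $\gamma>0$ the symmetry group is exactly $S$. That is, $f^\gamma(Ax,Av)=f^\gamma(x,v)$ for $A\in S$, and every Euclidean motion which leaves $\rho^\gamma$ invariant belongs to $S$.
\item[\rm(iii)] $\rho^\gamma$ and $U^\gamma$ are spherically symmetric outside $B_\gamma$.
\item[\rm(iv)] On $[0,\gamma_0[$ the maps $\gamma\mapsto\rho^\gamma$ and $\gamma\mapsto U^\gamma$ are continuous in $\|\cdot\|_{1,\infty}$ and $\|\cdot\|_{2,\infty}$ respectively. The map $\gamma\mapsto f^\gamma$ is continuous in $L^p(\R^6)$ in case {\rm(A)}, and in $\|\cdot\|_{1,\infty}$ in case {\rm(B)}.
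\end{itemize}}

For $N=1$ the solutions are axially symmetric. For $N=2$ and $n_1\perp n_2$ they are triaxial: $S$ is the group of order eight generated by three perpendicular reflections. If $N=3$ and $n_1,n_2,n_3$ are linearly independent and no two of them are orthogonal, then the three signs in the definition of $S$ must agree, and
\[
S=\{id,-id\}.
\]

Adding a constant to $U_0$ and $E_0$, we assume from now on that $U_0(0)=0$. Since $U_0$ increases with $|x|$ and $f_0$ is nontrivial, $E_0>0$. Spherically symmetric functions are also regarded as functions of $r=|x|$. Our first lemma controls spherically symmetric perturbations.

\begin{lemma}\label{ode}
Fix $R_0>0$, and consider functions $h\in C^1(\R^3\times\R)$ which are spherically symmetric in $x$ and satisfy $h(x,u)=0$ for $|x|\ge R_0$, $u\ge E_0$. Suppose that for one such $h$ the problem
\begin{equation}\label{radial}
\Delta U=4\pi h(x,U),\qquad U(0)=0,
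\end{equation}
has a spherically symmetric $C^2$ solution with $U(R_0)>E_0$ and $U'(R_0)>0$. Let $K:=B_{R_0}\times\{|u|\le1+\max_{B_{R_0}}|U|\}$. Then for every such $\tilde h$ close to $h$ in $C^1(K)$ the problem has a unique spherically symmetric solution $\tilde U$, and $\tilde U>E_0$ outside $B_{R_0}$. Moreover, $\tilde U$ and $\tilde\rho=\tilde h(\cdot,\tilde U)$ depend continuously on $\tilde h\in C^1(K)$ with respect to $\|\cdot\|_{2,\infty}$ and $\|\cdot\|_{1,\infty}$.
\end{lemma}
\prf
The problem is equivalent to
\[
U(r)=4\pi\int_0^r t\,(1-t/r)\,h(t,U(t))\,dt .
\]
The kernel is bounded on $[0,R_0]$. Picard iteration and Gronwall's lemma give existence, uniqueness, and continuous dependence in $C(B_{R_0})$. The identities $U'=4\pi r^{-2}\int_0^rt^2\rho\,dt$ and $U''=4\pi\rho-2U'/r$ upgrade this to $C^2(B_{R_0})$. Thus $\tilde U(R_0)>E_0$ and $\tilde U'(R_0)>0$. For $r\ge R_0$ the solution is therefore the increasing vacuum solution $\tilde U(R_0)+R_0^2\tilde U'(R_0)(1/R_0-1/r)$, and all claims follow. \prfe

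Next we replace $\Phi$ by a smooth and positive ansatz function.

\begin{lemma}\label{smooth}
For small $\gamma>0$ there are functions $\Phi_\gamma(E,L)$, smooth in $(\gamma,E,L)$, positive for $E<E_0$ and zero for $E\ge E_0$, which generate steady states $(\bar f_\gamma,\bar\rho_\gamma,\bar U_\gamma)$ as in {\rm($\Phi2$)} with $\bar U_\gamma(0)=0$. As $\gamma\to0$ these converge to $(f_0,\rho_0,U_0)$ in the norms of {\rm(iv)}.
\end{lemma}
\prf
Take $0\le\eta\in C_c^\infty(]0,1[^2)$ with integral $1$, and $\eta_0\in C^\infty(\R)$ positive for $E<E_0$ and zero otherwise. Set
\[
\Phi_\gamma(E,L):=\int\Phi(E+\gamma y_1,L+\gamma y_2)\,\eta(y)\,dy+\gamma\,\eta_0(E).
\]
Then $\Phi_\gamma\to\Phi$ in $L^p_{loc}(\R)$ in case (A), and in $C^1$ on bounded sets in case (B). In both cases $\int\Phi_\gamma(\frac12|v|^2+u,|x\times v|^2)\,dv$ converges in $C^1$ on bounded sets of $(x,u)$. In case (A) this follows from H\"older's inequality, because the integral equals $4\sqrt2\pi\int_u^{E_0}\Phi_\gamma(E)\sqrt{E-u}\,dE$ and $p>2$. Lemma~\ref{ode}, with any $R_0$ such that $U_0(R_0)>E_0$, gives the steady states and the convergence of $\bar\rho_\gamma$ and $\bar U_\gamma$.

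The convergence of $\bar f_\gamma$ is clear in case (B). In case (A) we approximate $\phi$ by continuous functions and use that
\[
\int_{B_{R_0}}\int|\psi(\tfrac12|v|^2+U(x))|^p\,dv\,dx\le C\int_0^{E_0}|\psi(E)|^p\,dE
\]
whenever $U\ge0$ and $\psi=0$ on $[E_0,\infty[$. \prfe

In the harmonic potential $V_0(x):=\frac12|x|^2$ the quantities $H_0:=|x|^2+|v|^2$ and $L$ are conserved. Let $\tau_1\ge\tau_2\ge0$ be the roots of $\tau^2-H_0\tau+L$. They are the squared singular values of the matrix with columns $x$ and $v$. Since $(\tau_1-|x|^2)(|x|^2-\tau_2)=(x\cdot v)^2$, we have
\begin{equation}\label{bracket}
\tau_2\le|x|^2\le\tau_1 .
\end{equation}
Hence the orbits with $(H_0,L)$ in
\[
D(\alpha,\beta):=\{(\tau_1+\tau_2,\tau_1\tau_2)\mid\alpha\le\tau_2\le\tau_1\le\beta\}
\]
stay in the region $\alpha\le|x|^2\le\beta$.

We now introduce the perturbations of $V_0$. Let $n$ be a unit vector, $\alpha>0$, $F\in C_c^\infty(]\alpha,\infty[)$, and $0\le a<\alpha/8$. Put $z:=n\cdot x$ and $R^2:=|x|^2-z^2$. The matrix $X:=a\,nn^T+xx^T$ has eigenvalues $\lambda\ge\nu\ge0$ and $0$, where
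\[
\lambda+\nu=a+|x|^2,\qquad\lambda\nu=aR^2,\qquad |x|^2\le\lambda\le|x|^2+a .
\]
For $|x|^2\ge\alpha/4$ the functions $\lambda$ and $\xi:=R^2/\lambda\in[0,1]$ are smooth in $(a,R^2,z^2)$, because the discriminant is at least $(|x|^2-a)^2$. Conversely,
\begin{equation}\label{coords}
\nu=a\xi,\quad R^2=\lambda\xi,\quad z^2=(\lambda-a)(1-\xi),\quad|x|^2=\lambda-a(1-\xi).
\end{equation}
For $a>0$ the level sets of $\lambda$ in this region are the oblate spheroids $R^2/\lambda+z^2/(\lambda-a)=1$. Define
\begin{equation}\label{W}
W:=\frac{aF(\lambda)}{\lambda-\nu},\qquad V_a:=\tfrac12\,(|x|^2+W),
\end{equation}
with $W=0$ where $\lambda\le\alpha$. This is a St\"ackel potential, and it is smooth in $(a,x)$. For completeness we verify its integrals.

\begin{lemma}\label{integrals}
The smooth functions
\[
H:=H_0+W,\quad I:=L+a\bigl(R^2+|v|^2-(n\cdot v)^2\bigr)+\nu W,\quad J:=\bigl(n\cdot(x\times v)\bigr)^2
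\]
are conserved in the potential $V_a$. Let $|x|^2\ge\alpha/4$, and let $v_1,v_2,v_3$ be the components of $v$ in an orthonormal eigenbasis of $X$ for $\lambda,\nu,0$, whose third vector is parallel to $n\times x$ if $R>0$. Then
\begin{equation}\label{HIJ}
\begin{aligned}
H&=\lambda+\nu-a+W+v_1^2+v_2^2+v_3^2,\\
I&=\lambda\nu+\nu W+\nu v_1^2+\lambda v_2^2+(\lambda+\nu)v_3^2,\qquad J=\lambda\xi\,v_3^2 .
\end{aligned}
\end{equation}
\end{lemma}
\prf
With $M:=(\operatorname{tr}X)\,id-X$ we have $I=\lambda\nu+v\cdot Mv+\nu W$. The eigenvalues of $M$ are $\nu,\lambda,\lambda+\nu$, and (\ref{HIJ}) follows. Only the conservation of $I$ for $a>0$ needs proof. Since $I-\nu W$ is conserved in the potential $V_0$, along orbits in $V_a$ we get
\[
\dot I=v\cdot\bigl(\nabla(\nu W)-M\nabla W\bigr).
\]
On the support of $W$ and off the axis, $\lambda$ and $\nu$ are simple eigenvalues of $X$. If $e$ is a unit eigenvector for either, the gradient of that eigenvalue is $2(e\cdot x)e$. Hence $M\nabla\lambda=\nu\nabla\lambda$ and $M\nabla\nu=\lambda\nabla\nu$. Regarding $W$ as a function of $(\lambda,\nu)$, we find
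\[
\nabla(\nu W)-M\nabla W=-\partial_\nu\bigl((\lambda-\nu)W\bigr)\nabla\nu=0 .
\]
On the axis the identity holds by continuity. \prfe

We can now assemble the solutions. The two ingredients are Proposition~\ref{core}, which produces a homogeneous core, and Proposition~\ref{shell}, which makes a single potential $V_a$ self-consistent.

\smallskip

\noindent{\bf Proof of the Theorem:}
Fix $\gamma>0$ and consider the steady state of Lemma~\ref{smooth}. The scaling
\begin{equation}\label{scaling}
f\mapsto\omega^{-2}f(x/\omega,v),\qquad U\mapsto U(x/\omega)
\end{equation}
preserves steady states and the stated properties of $\Phi_\gamma$. We use it to make the central density, which is positive, equal to $3/(4\pi)$. The factor $\omega$ is smooth in $\gamma$, and the scaling is undone at the end.

Let $b_j:=\delta^{4^j}$ for $j\ge0$. For small $\delta$, Proposition~\ref{core} provides a nearby smooth, spherically symmetric steady state
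\[
f_\delta=\phi(\tfrac12|v|^2+U_\delta)+f_*+\sum_{j=1}^NG_j(H_0,L)
\]
with $U_\delta=V_0$ for $|x|^2\le20\delta$. Here $\phi\ge0$ is smooth, $\supp G_j\subset D(20b_{j+1},b_{j-1})$, and $f_*$ solves the Vlasov equation for $U_\delta$ and vanishes for $7b_N\le|x|^2\le10b_1$.

Choose $F\in C_c^\infty(\R)$ which is positive on $]8,9[$ and zero elsewhere. Let $W_j$ and $V_{j,a}$ be given by (\ref{W}) with the axis $n_j$ and the function $F(\cdot/b_j)$. For small $a$,
\begin{equation}\label{location}
\supp W_j\subset\{7b_j<|x|^2\le9b_j\},
\end{equation}
and these regions are disjoint. Let $q_{j,a}$ be the function which Proposition~\ref{shell} associates with $W_j$ and the data
\[
\alpha=20b_{j+1},\quad\beta=b_{j-1},\quad G=G_j,\quad h(u)=\int\phi(\tfrac12|v|^2+u)\,dv .
\]
We define
\[
U:=U_\delta+\frac12\sum_{j=1}^NW_j,\qquad f:=\phi(\tfrac12|v|^2+U)+f_*+\sum_{j=1}^Nq_{j,a}.
\]
These functions are smooth in $(a,x,v)$ and reduce to $U_\delta$ and $f_\delta$ for $a=0$. The function $f$ is even in $v$ and compactly supported.

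Each term of $f$ solves the Vlasov equation for $U$. For the first term this is clear. The term $f_*$ vanishes wherever $U\neq U_\delta$. The term $q_{j,a}$ solves the equation for $V_{j,a}$ and is supported in $10b_{j+1}\le|x|^2\le7b_{j-1}$, where $U=V_{j,a}$ by (\ref{location}).

To check the Poisson equation, note that $h(U)-h(U_\delta)=\sum_j(h(V_{j,a})-h(V_0))$, since the $W_j$ have disjoint supports in the core. Therefore $\int f\,dv-\Delta U/(4\pi)$ differs from
\[
\sum_{j=1}^N\Bigl(\int q_{j,a}\,dv+h(V_{j,a})-\frac{\Delta V_{j,a}}{4\pi}\Bigr)
\]
by a function independent of $a$. By Proposition~\ref{shell}(c) it is itself independent of $a$. It vanishes for $a=0$, and so (\ref{poisson}) holds.

On the compact set $\{H_0\le14\delta\}$ we have $f_\delta\ge c>0$ by Proposition~\ref{core}(c), so $f>0$ there for small $a$. Outside this set all $q_{j,a}$ vanish. There $f=\phi(\frac12|v|^2+U)\ge0$ at points where $U\ne U_\delta$, and $f=f_\delta\ge0$ at all other points. This proves (i).

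Invariance under $S$ follows from Proposition~\ref{shell}(a). Conversely, let $a>0$, and let $x\mapsto Ax+x_0$ leave $\rho$ invariant. The centre of mass is the origin because $\rho$ is even, so $x_0=0$. Up to a constant $U$ is the Newtonian potential of $\rho$. Hence $A$ leaves $U$ invariant, and with it $\sum_jW_j$. By (\ref{location}) it maps each set $\supp W_j$ to itself. The outer boundary of this set is an oblate spheroid whose short axis is $\R n_j$. Thus $An_j=\pm n_j$, and (ii) is proved.

It remains to choose $\delta$ and $a$. By the last statements of the two propositions, the smallness conditions on $\delta$ are locally uniform in $\gamma$, and those on $a$ are locally uniform in $(\gamma,\delta)$. The solution depends continuously on $(\gamma,\delta,a)$ in the norms of (iv). The limits $a\to0$ and $\delta\to0$ are attained locally uniformly in $(\gamma,\delta)$ and in $\gamma$ respectively. Using a partition of unity we can therefore choose positive continuous functions $\delta(\gamma)$, and then $a(\gamma)$, with two properties: after the scaling is undone, the solution lies within distance $\gamma$ of $(\bar f_\gamma,\bar\rho_\gamma,\bar U_\gamma)$ in these norms, and the supports of the $W_j$ lie in $B_\gamma$. This gives (iii) and, by Lemma~\ref{smooth}, (iv). \prfe

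\noindent{\bf Remark:}
\begin{itemize}
\item[(a)] By (\ref{scaling}) with a factor $\omega(\gamma)\to1$ one can arrange that all $f^\gamma$ have the same mass as $f_0$.
\item[(b)] For fixed $\gamma$ and $\delta$ the solution is smooth in $a$. The spherically symmetric states $f_\delta$ are thus bifurcation points with respect to every $C^k$ norm. The function $F$ may be chosen differently in each shell, so the asymmetric solutions come in families which depend on arbitrary functions.
\item[(c)] There is no conflict with the symmetry results of \cite{GNN,AES}. For $\gamma>0$ the function $f^\gamma$ is not a function of $E$ and one component of the angular momentum. In particular, even for $N=1$ our families differ from those in \cite{R}.
\item[(d)] Two questions remain open. The first is whether a static solution can have trivial symmetry group. All potentials (\ref{W}) are even, and so are all functions which are constant along the orbits of $V_0$, so our construction cannot break the symmetry $x\mapsto-x$. The second is whether the field {\em outside} the support can fail to be axially symmetric.
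\end{itemize}

\section{Steady states with a homogeneous core}

Here we carry out the spherically symmetric part of the construction. Recall that $b_j=\delta^{4^j}$ for $j\ge0$, and put $b_{-1}:=E_0$.

\begin{prop}\label{core}
Let $\Phi$ be smooth, positive for $E<E_0$, and zero for $E\ge E_0$. Suppose that it generates a steady state $(\bar f,\bar\rho,\bar U)$ as in {\rm($\Phi2$)} with $\bar U(0)=0$ and $\bar\rho(0)=3/(4\pi)$. Let $\phi(E):=\Phi(E,0)$. Then there is $c>0$ such that for small $\delta>0$ there exists a smooth, spherically symmetric steady state $(f_\delta,\rho_\delta,U_\delta)$, with $0\le f_\delta\in C_c^\infty(\R^6)$ even in $v$, for which the following holds.
\begin{itemize}
\item[\rm(a)] $U_\delta=V_0$ for $|x|^2\le20\delta$.
\item[\rm(b)] $f_\delta=\phi(\frac12|v|^2+U_\delta)+f_*+\sum_{j=1}^NG_j(H_0,L)$. Here $G_j\in C_c^\infty(\R^2)$ is supported in $D(20b_{j+1},b_{j-1})$, and $f_*$ solves the Vlasov equation for $U_\delta$ and vanishes for $7b_N\le|x|^2\le10b_1$.
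\item[\rm(c)] $f_\delta\ge c$ for $H_0\le14\delta$.
\item[\rm(d)] As $\delta\to0$, the supports of $f_\delta$ stay bounded and
\[
\|f_\delta-\bar f\|_{1,\infty}+\|\rho_\delta-\bar\rho\|_{1,\infty}+\|U_\delta-\bar U\|_{2,\infty}\to0 .
\]
\end{itemize}
If $\Phi$ depends smoothly on a parameter, then the smallness condition on $\delta$ and the convergence in {\rm(d)} are locally uniform in it. The $G_j$ depend smoothly, and the steady state continuously in the norms of {\rm(d)}, on $\delta$ and the parameter.
\end{prop}

We write $s=|x|^2$. Fix $\chi\in C^\infty(\R;[0,1])$ with $\chi=1$ on $]-\infty,20]$ and $\chi=0$ on $[21,\infty[$, and a nonzero function $0\le k\in C_c^\infty(]\frac12,1[)$. The function
\[
\kappa(y):=\int_0^\infty k(y+t)\,t^{-1/2}\,dt
\]
is smooth, positive on $[0,\frac12]$, and zero for $y\ge1$. We also need the Abel operator
\[
\cC g(s):=\int_0^1\frac{g(\theta s)}{\sqrt{1-\theta}}\,d\theta,\qquad
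\cC^{-1}\sigma(t)=\frac1\pi\,(1+t\partial_t)\int_0^1\frac{\sigma(\theta t)\sqrt\theta}{\sqrt{1-\theta}}\,d\theta .
\]
The inversion formula is checked on monomials and extends to smooth functions by density. Both operators commute with $s\partial_s$, and their values at $s$ involve only the interval $[0,s]$.

\assertion{1}{Let $b>0$, let $g\in C^\infty([0,\infty[)$ be supported in $[0,b/4]$, and define $G$ on $\{L\ge0\}$ by
\begin{equation}\label{Gdef}
G(\tau_1+\tau_2,\tau_1\tau_2):=\frac{k(\tau_1/b)\,g(\tau_2)}{\pi\sqrt b\,(\tau_1-\tau_2)},\qquad\tau_1>\tau_2\ge0,
\end{equation}
and $G:=0$ elsewhere. Then $G$ is smooth, and $\int G(H_0,L)\,dv=\kappa(s/b)\,\cC g(s)$.}

\prf
On the support we have $\tau_1-\tau_2\ge b/4$, so the roots are smooth functions of $(H_0,L)$. Cylindrical coordinates in velocity space, with axis $x$, give
\[
\int G(H_0,L)\,dv=\frac\pi{\sqrt s}\iint_{L\ge0}G(H,L)\,\bigl(s(H-s)-L\bigr)_+^{-1/2}\,dH\,dL .
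\]
Now $s(H-s)-L=(\tau_1-s)(s-\tau_2)$ and $dH\,dL=(\tau_1-\tau_2)\,d\tau_1d\tau_2$. The integral splits into the asserted product. \prfe

Next we make the ansatz isotropic for small $L$. Let
\[
\Gamma(E,L):=\bigl(1-\chi(L/\delta)\bigr)\bigl(\Phi(E,L)-\phi(E)\bigr).
\]
Then $\phi+\Gamma$ is a convex combination of $\Phi(E,0)$ and $\Phi(E,L)$. In the potential $V_0$ its density falls short of $3/(4\pi)$ by
\[
\sigma_{N+1}(s):=\frac3{4\pi}-\int(\phi+\Gamma)\bigl(\tfrac12(s+|v|^2),\,s(v_1^2+v_2^2)\bigr)\,dv,\qquad0\le s\le1 .
\]
We remove this defect in $N+2$ steps, working outwards. Let $\delta$ be so small that $21\delta\le1$ and $21b_j\le b_{j-1}/4$ for all $j\ge0$. For $j=N+1,N,\dots,0$ define
\[
g_j:=\chi(\cdot/b_j)\;\cC^{-1}\Bigl[\frac{\sigma_j}{\kappa(\cdot/b_{j-1})}\Bigr],\qquad
\sigma_{j-1}:=\sigma_j-\kappa(\cdot/b_{j-1})\,\cC g_j ,
\]
where $g_j=0$ beyond $21b_j$. Let $G_j$ be given by (\ref{Gdef}) with $g=g_j$ and $b=b_{j-1}$.

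By construction $\sigma_{j-1}=0$ on $[0,20b_j]$, and hence $g_{j-1}=0$ there too. Consequently $G_j$ is supported in $D(20b_{j+1},b_{j-1})$ for $0\le j\le N$, and $G_{N+1}$ is supported in $D(0,b_N)$. From $\sigma_{-1}=0$ on $[0,20\delta]$ and Assertion~1 we obtain
\begin{equation}\label{flat}
\int\Bigl((\phi+\Gamma)(\tfrac12H_0,L)+\sum_{j=0}^{N+1}G_j(H_0,L)\Bigr)dv=\frac3{4\pi},\qquad|x|^2\le20\delta .
\end{equation}
Put $\Psi_\delta(E,L):=\phi(E)+\Gamma(E,L)+G_0(2E,L)$.

\assertion{2}{As $\delta\to0$ we have $\sup|G_j|\to0$ for all $j$. For $j\ge1$ the functions $G_j(H_0,L)$ tend to zero in $C^1(\R^6)$. The function $(x,v,u)\mapsto(\Psi_\delta-\Phi)(\frac12|v|^2+u,|x\times v|^2)$ tends to zero in $C^1$ on bounded sets.}

\prf
Consider the property
\begin{equation}\label{order}
|(s\partial_s)^m\sigma(s)|\le C_m\,s\quad\text{for all }m\ge0,\text{ with $C_m$ independent of $\delta$.}
\end{equation}
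The function $\sigma_{N+1}$ has it, because $\int\phi(\frac12|v|^2)\,dv=\bar\rho(0)=3/(4\pi)$ and $|\partial_E^l(L\partial_L)^m\Gamma|\le C_{l,m}L$ on bounded sets. The property is preserved by $\cC$ and $\cC^{-1}$, and by multiplication with $\chi(s/b)$, with $\kappa(s/b)$, and, on $[0,b/2]$, with $1/\kappa(s/b)$. The constants do not depend on $b$. By induction all $\sigma_j$ and $g_j$ satisfy (\ref{order}). In particular,
\[
|g_j|\le Cb_j,\qquad|g_j'|\le C,\qquad|G_j|\le C\,b_j\,b_{j-1}^{-3/2}.
\]
Singular values are Lipschitz functions of the matrix, so $|\nabla_{x,v}\tau_i|\le2\sqrt{\tau_i}$ on the support of $G_j(H_0,L)$. For $j\ge1$ we have $b_j=b_{j-1}^4$, and hence
\[
\|G_j(H_0,L)\|_{1,\infty}\le C\bigl(b_jb_{j-1}^{-3/2}+b_j^{1/2}b_{j-1}^{-3/2}+b_jb_{j-1}^{-2}\bigr)\le C\sqrt\delta .
\]

The difference $\Psi_\delta-\Phi=G_0(2E,L)-\chi(L/\delta)(\Phi-\phi)$ is supported in $L\le C\delta$. Using $d\tau_2=(dL-\tau_2\,dH)/(\tau_1-\tau_2)$ and $b_{-1}=E_0$, we find on bounded sets
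\[
|\Psi_\delta-\Phi|+|\partial_E(\Psi_\delta-\Phi)|\le C\delta,\qquad|\partial_L(\Psi_\delta-\Phi)|\le C .
\]
Since $|\nabla_{x,v}L|\le2\sqrt L\,(|x|+|v|)$, the last claim follows. \prfe

\assertion{3}{For small $\delta$ there is a steady state of the form
\[
f_\delta=\Psi_\delta(\tfrac12|v|^2+U_\delta,L)+\sum_{j=1}^{N+1}G_j(H_0,L)
\]
with all the properties stated in Proposition~\ref{core}.}

\prf
On the support of $G_0(2E,L)$ we have $0\le2E\le E_0+21\delta\le\frac32E_0$, so $\Psi_\delta=0$ for $E\ge E_0$. The functions $G_j(H_0,L)$ with $j\ge1$ are supported in $|x|^2\le\delta$. By Assertion~2,
\[
h_\delta(x,u):=\int\Psi_\delta(\tfrac12|v|^2+u,L)\,dv+\sum_{j=1}^{N+1}\int G_j(H_0,L)\,dv
\]
converges in $C^1$ on bounded sets to $\int\Phi(\frac12|v|^2+u,L)\,dv$. Lemma~\ref{ode} yields a solution $U_\delta$ of (\ref{radial}) with $h=h_\delta$ and, together with Assertion~2, statement (d).

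By (\ref{flat}), $V_0$ solves the same problem for $|x|^2\le20\delta$. Uniqueness gives (a). Thus $U_\delta$ is smooth near the origin, and elsewhere it solves a regular ordinary differential equation with smooth coefficients. By (a) every term of $f_\delta$ solves the Vlasov equation, and the Poisson equation holds by the definition of $h_\delta$.

Let $2c>0$ be the minimum of $\Phi$ on $[0,\frac34E_0]\times[0,1]$. Then $\phi+\Gamma\ge2c$ on this rectangle, and $\phi+\Gamma\ge0$ everywhere. For small $\delta$ the pair $(E,L)$ lies in the rectangle on the supports of all the terms $G_j$, and also where $H_0\le14\delta$. Since $\sup|G_j|\to0$, we obtain $f_\delta\ge0$ and (c).

For (b) put $f_*:=\Gamma(E,L)+G_0(2E,L)+G_{N+1}(H_0,L)$, and let $7b_N\le|x|^2\le10b_1$. The last two terms vanish there by (\ref{bracket}). If $E<E_0$, then $L\le|x|^2|v|^2\le20E_0\delta^4\le20\delta$, so the first term vanishes as well.

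Finally, the $G_j$ and $h_\delta$ are given by explicit formulas which are smooth in $\delta$ and in any parameter on which $\Phi$ depends smoothly. The constants above involve only finitely many derivatives of $\Phi$ on bounded sets and the lower bound $c$. The statements on parameters therefore follow from Lemma~\ref{ode}. \prfe

\section{Self-consistent spheroidal shells}

We now populate a single potential $V_a$, using only orbits which stay in a prescribed annulus. No sign condition is imposed here.

\begin{prop}\label{shell}
Let $n$ be a unit vector, $0<\alpha<\beta$, $F\in C_c^\infty(]\alpha,\beta[)$, $h\in C^\infty(\R)$, and let $G\in C_c^\infty(\R^2)$ be supported in $D(\alpha,\beta)$. Define $V_a$ by {\rm(\ref{W})}. Then there are $a_0>0$ and functions $q_a(x,v)$, smooth on $[0,a_0]\times\R^6$, with $q_0=G(H_0,L)$ and the following properties.
\begin{itemize}
\item[\rm(a)] $q_a$ is even in $v$, and $q_a(Ax,Av)=q_a(x,v)$ if $A\in O(3)$ and $An=\pm n$. It is supported in $\{\alpha/2\le|x|^2\le7\beta,\ H_0\le14\beta\}$.
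\item[\rm(b)] $q_a$ solves the Vlasov equation for the potential $V_a$.
\item[\rm(c)] The function $\int q_a\,dv+h(V_a)-\Delta V_a/(4\pi)$ does not depend on $a$.
\end{itemize}
If $\alpha,\beta,F,h,G$ depend smoothly on parameters, then so does $q_a$, and $a_0$ can be chosen locally uniformly.
\end{prop}

The proof rests on a two-dimensional Abel equation with variable kernel. Let $dm(\theta):=(\theta(1-\theta))^{-1/2}d\theta$ on $[0,1]$, and for $\psi\in C^\infty([0,1])$ set
\[
\cA\psi(y):=\int_0^1\psi(\theta y)\,dm(\theta)=\int_0^y\frac{\psi(w)\,dw}{\sqrt{w(y-w)}} .
\]
Testing on monomials shows that $\cA$ is a bijection of $C^\infty([0,1])$, with
\[
\cA^{-1}\sigma(y)=\frac1\pi\Bigl(\frac12+y\partial_y\Bigr)\int_0^1\frac{\sigma(\theta y)}{\sqrt{1-\theta}}\,d\theta=\frac{\sqrt y}\pi\,\partial_y\int_0^y\frac{\sigma(t)}{\sqrt{y-t}}\,dt .
\]

\begin{lemma}\label{abel}
Let $K\in C^\infty([0,1]^2\times[0,1]^2)$ be positive, and write $\theta y:=(\theta_1y_1,\theta_2y_2)$. For every $\sigma\in C^\infty([0,1]^2)$ the equation
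\[
\iint K(y,\theta y)\,\psi(\theta y)\,dm(\theta_1)\,dm(\theta_2)=\sigma(y)
\]
has a unique solution $\psi\in C^\infty([0,1]^2)$. If $\sigma$ vanishes for $y_1\le c$, then so does $\psi$. If $K$ and $\sigma$ depend smoothly on parameters, then so does $\psi$.
\end{lemma}
\prf
In one variable, Fubini's theorem and the second formula for $\cA^{-1}$ give
\[
\cA^{-1}\Bigl[\int_0^1K(y,\theta y)\psi(\theta y)\,dm(\theta)\Bigr]=K(y,y)\psi(y)+y\int_0^1K^\sharp(y,\theta y)\,\psi(\theta y)\,\frac{d\theta}{\sqrt\theta},
\]
with the smooth kernel $K^\sharp(y,w):=\pi^{-1}\partial_y\int_0^1K(w+\theta(y-w),w)\,dm(\theta)$. We apply this in both variables and divide by $K(y,y)$. The equation is then equivalent to
\[
\psi-\cV\psi=\tilde\sigma:=K(y,y)^{-1}\cA_1^{-1}\cA_2^{-1}\sigma .
\]
Here $\cV$ is a sum of three operators. Each integrates $\psi(\theta y)$, multiplied by a smooth function of $(y,\theta)$, against $y_i\theta_i^{-1/2}d\theta_i$ in one or both of the variables, with $\theta_i=1$ in the remaining one.

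Let $\|\psi\|_\Lambda:=\sup e^{-\Lambda(y_1+y_2)}|\psi(y)|$ with $\Lambda\ge1$. Splitting the integral at $\theta=\frac12$ shows that
\[
y_i\int_0^1e^{-\Lambda y_i(1-\theta)}\theta^{-1/2}\,d\theta\le\frac C\Lambda .
\]
Differentiate $\cV\psi$ with a multi-index $\mu$. The terms in which all derivatives fall on $\psi$ have the same form as $\cV\partial^\mu\psi$, apart from a factor $\theta^\mu\le1$. Hence
\[
\|\partial^\mu\cV\psi\|_\Lambda\le\frac C\Lambda\,\|\partial^\mu\psi\|_\Lambda+C_\mu\sum_{|\mu'|<|\mu|}\|\partial^{\mu'}\psi\|_\Lambda ,
\]
with $C$ independent of $\mu$. Take $\Lambda\ge4C$. For each $l$ and sufficiently small $\varepsilon$, the operator $\cV$ is then a contraction of $C^l$ in the norm $\sum_{|\mu|\le l}\varepsilon^{|\mu|}\|\partial^\mu\psi\|_\Lambda$. Thus $\psi=\sum_i\cV^i\tilde\sigma$ converges in every $C^l$. Each term vanishes for $y_1\le c$ if $\sigma$ does. The same estimates hold when $\mu$ includes derivatives with respect to parameters in a compact set. \prfe

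In what follows $H,I,J$ are the integrals from Lemma~\ref{integrals}. They are even in $v$ and invariant under all $A$ with $An=\pm n$. Define
\begin{align*}
\Pi(\lambda)&:=\lambda^3-(a+H)\lambda^2+I\lambda-aJ+a\lambda F(\lambda),\\
P(\xi)&:=a^2\xi^3-a(a+H)\xi^2+I\xi-J .
\end{align*}

\assertion{1}{Let $Q$ be smooth and zero for large $H$. For $\lambda\ge\alpha/2$ the density $\int Q(H,I,J)\,dv$ is a smooth function of $(a,\lambda,\xi)$, and for $\xi>0$
\begin{equation}\label{density}
\int Q(H,I,J)\,dv=\iiint Q(H,I,J)\,\bigl(-\Pi(\lambda)\bigr)_+^{-1/2}P(\xi)_+^{-1/2}J_+^{-1/2}\,dH\,dI\,dJ .
\end{equation}}

\prf
Smoothness follows from (\ref{HIJ}) and $\nu=a\xi$. By (\ref{HIJ}) the map from $y=(v_1^2,v_2^2,v_3^2)$ to $(H,I,J)$ is affine, with determinant $\lambda\xi(\lambda-\nu)$. Inserting (\ref{HIJ}) into $\Pi$ and $P$ gives its inverse:
\[
-\Pi(\lambda)=\lambda(\lambda-\nu)\,y_1,\qquad P(\xi)=\xi(\lambda-\nu)\,y_2,\qquad J=\lambda\xi\,y_3 .
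\]
Summing over the eight octants we have $dv=(y_1y_2y_3)^{-1/2}dy$ on $]0,\infty[^3$. Since $-\Pi(\lambda)P(\xi)J=(\lambda\xi(\lambda-\nu))^2y_1y_2y_3$, formula (\ref{density}) follows. \prfe

To locate supports we use that $|H-H_0|+|I-L|\le Ca$ wherever $H$ is bounded. Together with (\ref{bracket}) and the continuity of the roots this gives, as $a\to0$,
\begin{equation}\label{supports}
\operatorname{dist}\bigl((H,I),D(\alpha',\beta')\bigr)=O(a)\ \Longrightarrow\ \alpha'-o(1)\le|x|^2\le\beta'+o(1).
\end{equation}

We seek $q_a$ in the form $G(H,I)+q^{(1)}+q^{(2)}$. Property (c) then requires that $q^{(1)}+q^{(2)}$ have the density
\[
\sigma:=\int G(H_0,L)\,dv-\int G(H,I)\,dv+h(V_0)-h(V_a)+\frac{\Delta W}{8\pi}.
\]
This is a smooth function of $(a,\lambda,\xi)$. For the last term this follows from (\ref{coords}) and the identity $\Delta=4R^2\partial_{R^2}^2+4\partial_{R^2}+4z^2\partial_{z^2}^2+2\partial_{z^2}$ for functions of $(R^2,z^2)$. We have $\sigma=0$ for $a=0$. By (\ref{supports}), $\sigma$ is supported in $3\alpha/4\le\lambda\le3\beta/2$ for small $a$.

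\assertion{2}{For small $a$ there is a function $q^{(1)}=Q(H,I,J)$, smooth in $(a,x,v)$ and zero for $a=0$, which is supported in $\{\alpha/2<|x|^2<7\beta,\ H_0\le14\beta\}$ and satisfies $\int q^{(1)}dv=\sigma$ for $\lambda\le2\beta$.}

\prf
We label orbits by $H$, by their inner turning point $t$ in $\lambda$, and by their turning point $w$ in $\xi$. Let
\[
\Omega:=[6\beta,7\beta]\times[\alpha/2,5\beta/2]\times[-1,2].
\]
For $(H,t,w)\in\Omega$ the equations $\Pi(t)=0$, $P(w)=0$ are linear in $(I,J)$, with determinant $aw-t\ne0$. They define a map $Z_a(H,t,w):=(H,I,J)$ which is smooth in all variables, including $a$. For $a=0$ we have
\[
I=t(H-t),\qquad J=wI .
\]
Since $H-2t\ge\beta$, the map $Z_0$ is a diffeomorphism of a neighbourhood of $\Omega$ onto its image. Hence $Z_a$ is a diffeomorphism of $\Omega$ onto its image for small $a$.

Let $(H,I,J)=Z_a(H,t,w)$, $\lambda\in[\alpha/2,5\beta/2]$, and $\xi\in[0,1]$. Because $\Pi(t)=P(w)=0$, we can factor
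\[
-\Pi(\lambda)=(\lambda-t)\,m_1,\qquad P(\xi)=(\xi-w)\,m_2,\qquad J=-P(0)=w\,m_3 ,
\]
with smooth functions $m_i$ of $(a,\lambda,\xi,H,t,w)$. For $a=0$ these are $m_1=\lambda(H-\lambda-t)$ and $m_2=m_3=t(H-t)$. All three are therefore positive for small $a$.

Fix a nonzero $0\le k_1\in C_c^\infty(]6,7[)$, and $\zeta\in C^\infty(\R)$ with $\zeta=1$ on $]-\infty,2]$ and $\zeta=0$ on $[\frac94,\infty[$. The kernel
\[
K(\lambda,\xi,t,w):=\int k_1(H/\beta)\,\frac{|\det DZ_a|}{\sqrt{m_1m_2m_3}}\,dH
\]
is smooth and positive. We apply Lemma~\ref{abel}, after mapping $[\alpha/2,5\beta/2]$ affinely onto $[0,1]$. It gives a smooth solution $\psi$ of
\begin{equation}\label{volterra}
\int_{\alpha/2}^\lambda\int_0^\xi\frac{K(\lambda,\xi,t,w)\,\psi(t,w)\,dw\,dt}{\sqrt{(t-\alpha/2)(\lambda-t)}\,\sqrt{w(\xi-w)}}=\sigma(\lambda,\xi)
\end{equation}
on $[\alpha/2,5\beta/2]\times[0,1]$. This solution depends smoothly on $a$. It vanishes for $t\le3\alpha/4$, and identically for $a=0$. We extend it smoothly in $w$, with compact support in $]-1,2[$, by a fixed linear extension operator \cite{Se}. Now define
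\[
Q\bigl(Z_a(H,t,w)\bigr):=k_1(H/\beta)\,\zeta(t/\beta)\,\frac{\psi(t,w)}{\sqrt{t-\alpha/2}},
\]
and $Q:=0$ outside $Z_a(\Omega)$. The right hand side is supported in the interior of $\Omega$, so $Q$ is smooth.

Substitute $Z_a$ in (\ref{density}). The domain of integration becomes $t<\lambda$, $0<w<\xi$. For $\alpha/2\le\lambda\le2\beta$ we have $\zeta(t/\beta)=1$ on this domain, and the density is the left hand side of (\ref{volterra}).

On the support of $Q$ we have $H<7\beta$, and $(H,I)$ lies within $O(a)$ of $D(3\alpha/4,7\beta-3\alpha/4)$. By (\ref{supports}) the support of $q^{(1)}$ is as claimed. In particular, both $\sigma$ and the density of $q^{(1)}$ vanish for $\lambda\le\alpha/2$. \prfe

The remainder $\sigma_1:=\sigma-\int q^{(1)}dv$ vanishes for $a=0$, and for small $a$ it is supported in $3\beta/2\le|x|^2\le7\beta$. In this region $V_a=V_0$. By (\ref{coords}) and Assertion~1, $\sigma_1$ is a smooth function of $a$, $s=|x|^2$, and $R^2/s\in[0,1]$. We remove it without enlarging this region.

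\assertion{3}{There is a function $q^{(2)}$ of $H_0$, $L$, and $J$, smooth in $(a,x,v)$ and zero for $a=0$, which vanishes unless $(H_0,L)\in D(3\beta/2,7\beta)$ and satisfies $\int q^{(2)}dv=\sigma_1$.}

\prf
Let $\hat\sigma(s,\cdot):=\sqrt s\,\cA^{-1}[\sigma_1(s,\cdot)]$. Fix $k_2\in C_c^\infty(]\frac32,7[)$ with integral $1$, and put $k_\beta:=\beta^{-1}k_2(\cdot/\beta)$. The function
\[
\hat\sigma(s,w)\,k_\beta(t)+k_\beta(s)\,\hat\sigma(t,w)-k_\beta(s)\,k_\beta(t)\int\hat\sigma(t',w)\,dt'
\]
is smooth on $\R^2\times[0,1]$ and symmetric in $(s,t)$. Its integral with respect to $t$ is $\hat\sigma(s,w)$. By Whitney's theorem \cite{Wh}, a smooth function which is even in one variable is a smooth function of the square of that variable and of the remaining ones. Since $(s-t)^2=(s+t)^2-4st$, our function equals $\Theta(s+t,st,w)$, where $\Theta(H,L,w)$ is smooth on $\{4L\le H^2\}\times[0,1]$. It is supported in $D(3\beta/2,7\beta)\times[0,1]$, and
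\begin{equation}\label{lines}
\int\Theta\bigl(H,s(H-s),w\bigr)\,dH=\hat\sigma(s,w).
\end{equation}

For $4L\le H^2$ let
\[
\tilde G(H,L,w):=\frac1\pi\int_0^\infty\partial_L\Theta(H,L-y,w)\,\frac{dy}{\sqrt y}.
\]
This function is smooth, and Abel's formula gives
\begin{equation}\label{half}
\int\tilde G(H,L,w)\,(\ell-L)_+^{-1/2}\,dL=\Theta(H,\ell,w),\qquad4\ell\le H^2 .
\end{equation}
Increasing $L$ at fixed $H$ moves the roots of $\tau^2-H\tau+L$ towards each other. Hence $\tilde G$, like $\Theta$, is supported in $D(3\beta/2,7\beta)\times[0,1]$. In particular $L$ is bounded away from zero on its support. Since $0\le J\le L$, the function
\[
q^{(2)}:=\tilde G(H_0,L,J/L)
\]
is smooth.

We compute its density from (\ref{density}) with $a=0$. In that case $\lambda=s$, $\xi=R^2/s$, $-\Pi(s)=s(s(H-s)-L)$, and $P(\xi)=L\xi-J$. Substituting $J=Lw$ and using (\ref{half}) and (\ref{lines}), we obtain
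\begin{align*}
\int q^{(2)}dv&=\frac1{\sqrt s}\iint\cA[\tilde G(H,L,\cdot)](\xi)\,\bigl(s(H-s)-L\bigr)_+^{-1/2}\,dL\,dH\\
&=\frac1{\sqrt s}\,\cA[\hat\sigma(s,\cdot)](\xi)=\sigma_1 ,
\end{align*}
as required. \prfe

It remains to check that $q_a:=G(H,I)+q^{(1)}+q^{(2)}$ has the properties stated in Proposition~\ref{shell}. Clearly $q_0=G(H_0,L)$. Property (a) follows from Assertions~2 and~3, from (\ref{bracket}), and from (\ref{supports}). The first two terms solve the Vlasov equation for $V_a$ by Lemma~\ref{integrals}. The third solves it for $V_0$ and vanishes on a neighbourhood of $\supp W$, so (b) holds. Property (c) holds because $q^{(1)}+q^{(2)}$ has the density $\sigma$.

Each step above is either an explicit formula with fixed cut-off functions or an application of Lemma~\ref{abel}, and so preserves smooth dependence on parameters. The restrictions on $a$ are finitely many open conditions on compact sets, and are therefore locally uniform. This proves Proposition~\ref{shell}. \prfe

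\begin{thebibliography}{99}

\bibitem{AES} {\sc An, J., Evans, N.~W., Sanders, J.~L.}: Reflection symmetries of isolated self-consistent stellar systems. {\em Mon. Not. R. Astron. Soc.} {\bf 467} (2017); arXiv:1610.01701.

\bibitem{AKR} {\sc Andr\'easson, H., Kunze, M., Rein, G.}: Existence of axially symmetric static solutions of the Einstein-Vlasov system. {\em Commun. Math. Phys.} {\bf 308}, 23--47 (2011).

\bibitem{BFH} {\sc Batt, J., Faltenbacher, W., Horst, E.}: Stationary spherically symmetric models in stellar dynamics. {\em Arch. Rational Mech. Anal.} {\bf 93}, 159--183 (1986).

\bibitem{B} {\sc Bishop, J.~L.}: {\em Astrophys. J.} {\bf 322}, 618 (1987).

\bibitem{CPD} {\sc Campos, J., del Pino, M., Dolbeault, J.}: Relative equilibria in continuous stellar dynamics. {\em Commun. Math. Phys.} {\bf 300}, 765--788 (2010).

\bibitem{dZ} {\sc de Zeeuw, T.}: Elliptical galaxies with separable potentials. {\em Mon. Not. R. Astron. Soc.} {\bf 216}, 273--334 (1985).

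\bibitem{GNN} {\sc Gidas, B., Ni, W.-M., Nirenberg, L.}: Symmetry and related properties via the maximum principle. {\em Commun. Math. Phys.} {\bf 68}, 209--243 (1979).

\bibitem{GLT} {\sc G\'omez-Serrano, J., Liehr, L., Taylor, M.~A.}: Counterexamples to Grad's conjecture. arXiv:2609.24739 (2026).

\bibitem{GR} {\sc Guo, Y., Rein, G.}: Stable models of elliptical galaxies. {\em Mon. Not. R. Astron. Soc.} {\bf 344}, 1296--1306 (2003).

\bibitem{HZ} {\sc Hunter, C., de Zeeuw, P.~T.}: Triaxial galaxy models with thin tube orbits. {\em Astrophys. J.} {\bf 389}, 79 (1992).

\bibitem{JS} {\sc Jang, J., Seok, J.}: On uniformly rotating binary stars and galaxies. {\em Arch. Rational Mech. Anal.} {\bf 244} (2022).

\bibitem{LMR} {\sc Lemou, M., M\'ehats, F., Rapha\"el, P.}: Orbital stability of spherical galactic models. {\em Invent. Math.} {\bf 187}, 145--194 (2012).

\bibitem{LP} {\sc Lions, P.-L., Perthame, B.}: Propagation of moments and regularity for the 3-dimensional Vlasov-Poisson system. {\em Invent. Math.} {\bf 105}, 415--430 (1991).

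\bibitem{LB} {\sc Lynden-Bell, D.}: Stellar dynamics. Potentials with isolating integrals. {\em Mon. Not. R. Astron. Soc.} {\bf 124}, 95--123 (1962).

\bibitem{Pf} {\sc Pfaffelmoser, K.}: Global classical solutions of the Vlasov-Poisson system in three dimensions for general initial data. {\em J. Differential Equations} {\bf 95}, 281--303 (1992).

\bibitem{R} {\sc Rein, G.}: Stationary and static stellar dynamic models with axial symmetry. {\em Nonlinear Anal.} {\bf 41}, 313--344 (2000); arXiv:math-ph/9806005.

\bibitem{R2} {\sc Rein, G.}: Collisionless kinetic equations from astrophysics---the Vlasov-Poisson system. In: {\em Handbook of Differential Equations: Evolutionary Equations}, Vol.~3, Elsevier (2007).

\bibitem{RZ} {\sc Robijn, F.~H.~A., de Zeeuw, P.~T.}: Three-integral oblate galaxy models. {\em Mon. Not. R. Astron. Soc.} {\bf 279}, 673 (1996).

\bibitem{SE} {\sc Sanders, J.~L., Evans, N.~W.}: Self-consistent triaxial models. {\em Mon. Not. R. Astron. Soc.} {\bf 454} (2015); arXiv:1507.04129.

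\bibitem{Sch} {\sc Schulze, A.}: Existence of axially symmetric solutions to the Vlasov-Poisson system depending on Jacobi's integral. arXiv:0803.1933 (2008).

\bibitem{Schw} {\sc Schwarzschild, M.}: A numerical model for a triaxial stellar system in dynamical equilibrium. {\em Astrophys. J.} {\bf 232}, 236--247 (1979).

\bibitem{Se} {\sc Seeley, R.~T.}: Extension of $C^\infty$ functions defined in a half space. {\em Proc. Amer. Math. Soc.} {\bf 15}, 625--626 (1964).

\bibitem{St} {\sc Statler, T.~S.}: Self-consistent models of perfect triaxial galaxies. {\em Astrophys. J.} {\bf 321}, 113 (1987).

\bibitem{SW1} {\sc Strauss, W.~A., Wu, Y.}: Steady states of rotating stars and galaxies. {\em SIAM J. Math. Anal.} {\bf 49}, 4865--4914 (2017).

\bibitem{SW2} {\sc Strauss, W.~A., Wu, Y.}: Global continuation of a Vlasov model of rotating galaxies. {\em Kinet. Relat. Models} {\bf 16} (2023).

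\bibitem{Wh} {\sc Whitney, H.}: Differentiable even functions. {\em Duke Math. J.} {\bf 10}, 159--160 (1943).

\end{thebibliography}

\end{document}
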